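\documentclass[11pt,a4paper]{article}

\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumitem}
\setlist[enumerate]{label={(\roman*)}}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\reals}{\mathbb{R}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\Hrad}{\mathcal{H}_{\mathrm{rad}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Unique ergodicity of horocyclic flows and horospherical foliations without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

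\begin{document}

\setlength{\parskip}{0.5ex plus 0.5ex minus 0.2ex}
\maketitle

\begin{abstract}
We prove that every horocyclic flow of a compact surface of genus at least $2$ without conjugate points is uniquely ergodic, with no assumption on strips or on Green bundles. The same holds for the horospherical foliation of a compact manifold without conjugate points and with hyperbolic fundamental group, provided that geodesic rays diverge, and we show that in dimension $3$ they always do. In nonpositive curvature, unique ergodicity characterizes rank $1$. The proofs rest on a classification of invariant measures on the space of horofunctions of a metric space.
\end{abstract}

\section{Introduction}

Unique ergodicity is one of the basic rigidity properties of horocyclic flows. H.~Furstenberg discovered it on compact hyperbolic surfaces \cite{Fur}, B.~Marcus established it in variable negative curvature \cite{Mar}, and R.~Bowen and B.~Marcus obtained its counterpart in higher dimension \cite{BM}. For nonflat compact surfaces of nonpositive curvature, S.~Burniol Clotet proved uniqueness among the measures carried by the horocycles of rank $1$ recurrent vectors, and unique ergodicity when there are no flat strips \cite{BC1}. In this article we keep only the absence of conjugate points, and we also leave dimension $2$.

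Our manifolds are $C^\infty$, connected, boundaryless and of dimension at least $2$. An unstable horosphere consists of the gradient vectors of a Busemann function along one of its level sets. On an oriented surface, a continuous flow on the unit tangent bundle having these curves as orbits is called a horocyclic flow.

\begin{theoremalpha}\label{A}
Let $M$ be an oriented compact Riemannian surface of genus at least $2$ without conjugate points. Then every horocyclic flow on $T^1M$ is uniquely ergodic.
\end{theoremalpha}

The best earlier result for these surfaces, also due to Burniol Clotet \cite{BC2}, requires the Green bundles to be continuous. This holds in nonpositive curvature but not in general \cite{BBB}. A torus without conjugate points is flat \cite{Hopf}, and its horocyclic flows are not uniquely ergodic, so Theorem~\ref{A} settles the question for compact surfaces.

In higher dimension, we say that the horospherical foliation is \textit{uniquely ergodic} if it has exactly one nonzero holonomy invariant transverse Radon measure, up to a constant factor. We will use the following divergence property of the universal cover $X$ of $M$:
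\begin{equation}\tag{Div}\label{div}
\text{if } y_n\to\infty \text{ and } \sup_n d(y_n,z_n)<\infty, \text{ then } \angle_x(y_n,z_n)\to0 \text{ for all } x\in X.
\end{equation}
When $\pi_1(M)$ is Gromov hyperbolic, \eqref{div} amounts to the visibility axiom of P.~Eberlein \cite{Eb}; see \cite[Section 2]{Kn}.

\begin{theoremalpha}\label{B}
Let $M$ be a compact Riemannian manifold without conjugate points.
\begin{enumerate}
\item Assume that $\pi_1(M)$ is Gromov hyperbolic and, if $\dim M\ge4$, that \eqref{div} holds. Then the unstable horospheres form a continuous foliation of $T^1M$, and this foliation is uniquely ergodic.
\item Assume that $M$ has nonpositive curvature. Then the horospherical foliation is uniquely ergodic if and only if $M$ has rank $1$.
\end{enumerate}
\end{theoremalpha}

The proofs in \cite{BC1,BC2} use a uniformly expanded parametrization of the horocycles. We work instead with the action of the fundamental group on the space $\Hor$ of horofunctions, which is the space of leaves in the universal cover. Let $\Hrad\subset\Hor$ be the set of horofunctions centered at radial, or conical, limit points. It is all of $\Hor$ when the quotient is compact. Invariant measures on $\Hrad$ were studied by T.~Roblin in $\mathrm{CAT}(-1)$ spaces \cite{Rob}, and the result closest to ours is the following theorem of I.~Choi and D.~M.~Kim. An isometry is called squeezing if the segments with a long projection to its axis come arbitrarily close to that axis.

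\begin{theorem*}\cite{CK}
Let $\Gamma$ be a group, not virtually cyclic, acting properly by isometries on a proper geodesic space. Assume that the translation lengths of its squeezing elements generate a dense subgroup of $\reals$. Then $\Hrad$ carries a nonzero invariant Radon measure if and only if $\Gamma$ is divergent, and this measure is unique up to a factor.
\end{theorem*}

In nonpositive curvature, rank $1$ closed geodesics are squeezing. The ``if'' part of Theorem~\ref{B}(ii) can therefore also be derived from this result, after checking the condition on the lengths. But an axis that lies in a strip is never squeezing, and we do not know whether the manifolds of Theorem~\ref{B}(i) always have a squeezing axis. Our next result needs a single contracting axis $a$ with only one horofunction, up to constants, at each of its ends $a^\pm$. We call such an axis \textit{simple} (Definition~\ref{def}); it may lie in a strip. Let $b^\pm$ be its Busemann functions, with $b^\pm(a(t))=\mp t$, and let $L$ be the closed subgroup of $\reals$ generated by the finite numbers of the form
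\[
\inf_{x\in X}\big(b^-(x)+b^+(g^{-1}x)\big),\qquad g\in\Gamma.
\]

\begin{theoremalpha}\label{C}
Let $\Gamma$ be a group, not virtually cyclic, acting properly by isometries on a proper geodesic space $X$, and assume that some element of $\Gamma$ has a simple contracting axis. Then $\Hrad$ carries exactly one nonzero invariant Radon measure, up to a factor, if and only if $\Gamma$ is divergent and $L=\reals$. If $L=\reals$ and $\Gamma$ is not divergent, it carries none.

Moreover, $L=\reals$ if the closure of $\Gamma a^+$ is connected, or if the translation lengths of the simple contracting axes generate a dense subgroup of $\reals$.
\end{theoremalpha}

Squeezing axes are simple and contracting, so this extends the theorem of Choi and Kim. The plan of the proof is to show that an ergodic measure is quasi-invariant under the addition of constants. It goes back to \cite{ANSS,Sar}, and was carried out with conjugates of axial isometries in \cite{LL,CK}. Our shadow estimates are variants of those of R.~Coulon and W.~Yang \cite{Cou,Yang}. What replaces squeezing is the continuity of the function $(k,h)\mapsto\inf(k+h)$ on pairs of horofunctions lying towards opposite ends of the axis. It gives exact limits even when geodesics do not approach each other.

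The case of dimension $3$ in Theorem~\ref{B} relies on a geometric result of independent interest. Divergence of rays was proved for surfaces by L.~W.~Green \cite{Gre}, and in higher dimension it is usually taken as a hypothesis, as in \cite{Kn}.

\begin{theoremalpha}\label{D}
Let $M$ be a compact Riemannian manifold of dimension at most $3$ without conjugate points and with Gromov hyperbolic fundamental group. Then its universal cover satisfies \eqref{div}.
\end{theoremalpha}

We have not been able to remove \eqref{div} in dimension $4$ and higher, because the last step of the proof of Theorem~\ref{D} is a Sard theorem that fails there. Note that rays diverge as soon as horospheres depend continuously on their normal vectors \cite{Rug}.

The paper is arranged as follows. Section~\ref{S2} contains the geometry of horofunctions near a contracting axis. In Section~\ref{S3} we study the invariant measures and prove Theorem~\ref{C}. Section~\ref{S4} is devoted to Theorem~\ref{D}, and in Section~\ref{S5} we deduce Theorems~\ref{A} and~\ref{B}.

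\section{On horofunctions and contracting axes}\label{S2}

We begin with the space on which our measures live. Then we use a contracting axis to build a family of shadows with a good covering property. In this section and the next, $X$ is a proper geodesic metric space with a base point $o$, and $\Gamma$ is a group, not virtually cyclic, acting properly on $X$ by isometries. We write $|g|=d(o,go)$.

\subsection{The space of horofunctions}

For $x\in X$ put $b_x=d(x,\cdot)-d(x,o)$. The closure $\bar X$ of this family, for the locally uniform convergence, is a compact metrizable space containing $X$ as an open dense subset. We fix a distance on $\bar X$, write $b_z$ for the function corresponding to $z\in\bar X$, and put $\partial X=\bar X\setminus X$. If $\xi\in\partial X$, then $b_\xi$ takes the value $-r$ on the sphere of center $o$ and radius $r$, for every $r>0$.

Let $\bar\Hor\cong\bar X\times\reals$ be the set of functions $h=b_z+t$. They are $1$-Lipschitz. The point $z=[h]$ is the \textit{center} of $h$, and $t=h(o)$. The space of \textit{horofunctions} is $\Hor\cong\partial X\times\reals$. The group acts by $gh=h\circ g^{-1}$, that is,
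\begin{equation}\label{action}
g(b_z+t)=b_{gz}+t+b_z(g^{-1}o).
\end{equation}
For $k,h\in\bar\Hor$ we set
\[
\pair kh=\inf_X\,(k+h)\in[-\infty,+\infty).
\]
This pairing is $\Gamma$-invariant and upper semicontinuous, and $\pair{b_x}h=h(x)-d(o,x)$ for $x\in X$.

For $R>0$ and $g\in\Gamma$, let
\[
O_R(g)=\{\xi\in\partial X\mid b_\xi(go)\le R-|g|\}.
\]
Recall that $b_\xi(go)\ge-|g|$ for all $\xi$. A point of $\partial X$ is \textit{radial} if, for some $R$, it lies in $O_R(g)$ for infinitely many $g$. The horofunctions with radial center form an invariant Borel set $\Hrad$, equal to $\Hor$ if $X/\Gamma$ is compact. A measure \textit{carried} by $\Hrad$ is a Radon measure on $\Hor$ which vanishes on the complement of $\Hrad$.

The critical exponent $\delta\in[0,\infty]$ is the abscissa of convergence of $\sum_g e^{-s|g|}$. We say that $\Gamma$ is \textit{divergent} if $\delta$ is finite and the series diverges at $s=\delta$.

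\subsection{Geometry of a contracting axis}

An \textit{axis} of $\gamma\in\Gamma$ is an isometric map $a:\reals\to X$ with $\gamma a(t)=a(t+\ell)$, where $\ell>0$ is the translation length. The points $a(t)$ converge to points $a^\pm\in\partial X$ as $t\to\pm\infty$. We call $s$ a \textit{foot} of $x\in X$ if $a(s)$ is a point of the axis nearest to $x$.

\begin{definition}\label{def}
The axis $a$ is \textit{contracting} if there is $D>0$ such that, whenever $x$ and $y$ have feet $s$ and $t$ with $t-s\ge D$, every geodesic segment from $x$ to $y$ passes within distance $D$ of each point of $a([s,t])$. It is \textit{simple} if every sequence $x_n$ having feet $s_n\to+\infty$ converges to $a^+$ in $\bar X$, and every sequence having feet $s_n\to-\infty$ converges to $a^-$.
\end{definition}

The first condition is one of the usual equivalent forms of strong contraction. Taking $x=y$, we see that two feet of one point differ by at most $2D$. For a squeezing axis, given $\varepsilon>0$, the segments pass within $\varepsilon$ of $a(r)$ as soon as $r-s$ and $t-r$ are large. If $x_n$ has feet tending to $+\infty$, this gives $\limsup_n|b_{x_n}(x)-b_{a(r)}(x)|\le2\varepsilon$ for large $r$, and the same holds at the other end. So squeezing axes are simple.

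We fix a contracting axis $a$ of an element $\gamma$, and we take $o=a(0)$. The functions $b^\pm=b_{a^\pm}$ satisfy
\[
\gamma b^+=b^++\ell,\qquad \gamma^{-1}b^-=b^-+\ell,\qquad \pair{b^-}{b^+}=0.
\]
For $j\in\mathbb Z$, let $B_j$ be the closed ball of center $a(jD)$ and radius $D$. Let $U_j$ be the complement in $\bar X$ of the closure of the set of points having a foot $\le jD$. The sets $U_j$ are open and decrease with $j$, and $U_j\cap X$ consists of the points all of whose feet exceed $jD$.

\begin{lemma}\label{gate}
If $[k]\notin U_j$ and $[h]\in\overline{U_{j+1}}$, then $\pair kh=\min_{B_j}(k+h)$. In particular, the pairing is finite and continuous on the set of such pairs.
\end{lemma}

\begin{proof}
Take $x_n\to[k]$ with a foot $\le jD$ and $y_n\to[h]$ with a foot $>(j+1)D$. The function $b_{x_n}+b_{y_n}$ is minimal along a segment from $x_n$ to $y_n$, hence at a point $p_n\in B_j$. Any accumulation point of $p_n$ minimizes $k+h$.
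\end{proof}

We will mostly use the following case. If $x\in X$ and $z\in\bar X$, and if one of these points is outside $gU_j$ while the other is in $g\overline{U_{j+1}}$, then
\begin{equation}\label{through}
b_z(x)=d(x,p)+b_z(p)\quad\text{for some }p\in gB_j.
\end{equation}
From now until the end of Section~\ref{S3}, the axis $a$ is also simple.

\begin{lemma}\label{dyn}
\begin{enumerate}
\item The sets $U_j$ form a basis of neighborhoods of $a^+$, and their complements form a basis of neighborhoods of $a^-$.
\item As $n\to+\infty$, $\gamma^{\pm n}$ converges to $a^\pm$ uniformly on compact subsets of $\bar X\setminus\{a^\mp\}$.
\item The pairing is finite and continuous at $(k,h)$ if the centers are distinct and one of them is in $\Gamma a^+\cup\Gamma a^-$.
\item If $[h]\ne a^-$, then $\gamma^nh-n\ell\to b^++\pair{b^-}h$ as $n\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $j$ we have $a^+\in\overline{U_j}$ and $a^-\notin U_j$. Since $\pair{b^\pm}{b^\pm}=-\infty$, Lemma~\ref{gate} forces $a^+\in U_j$ and $a^-\notin\overline{U_j}$ for every $j$. These neighborhoods shrink to $a^+$ and $a^-$ because the axis is simple. This proves (i). Item (ii) follows, since $\gamma^nU_i\subset U_j$ when $iD+n\ell\ge jD$. In (iii), after moving the pair by $\Gamma$ and possibly exchanging $k$ and $h$, there is $j$ with $[k]\notin\overline{U_j}$ and $[h]\in U_{j+1}$. So Lemma~\ref{gate} applies near $(k,h)$.

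In (iv), we know from (ii) that $\gamma^nh-c_n\to b^+$, where $c_n=(\gamma^nh)(o)$. Pairing with $b^-$ and using (iii), we get $n\ell+\pair{b^-}h-c_n\to0$.
\end{proof}

Thus $L$ is the closed group generated by the numbers $\pair{b^-}{gb^+}$ with $ga^+\ne a^-$.

\begin{lemma}\label{finite}
The orbits $\Gamma a^\pm$ are infinite. For each $j$ there is a finite set $F_j\subset\Gamma$ such that, for every $z\in\bar X$, there are $f,f'\in F_j$ with $fz\notin U_{-j}$ and $f'z\in U_j$.
\end{lemma}

\begin{proof}
Suppose that $ga^+=a^+$. Then $ga(t)\to a^+$ as $t\to+\infty$, so the line $ga$ meets $B_j$ for all large $j$. Hence, for all large $n$, there is $m_n$ with $|\gamma^{-n}g\gamma^{m_n}|\le2D+\ell$. By properness, $\gamma^kg=g\gamma^m$ for some $k\ne0$ and some $m$. The line $ga$ is then invariant by $\gamma^k$, so it has points with feet tending to $+\infty$ and to $-\infty$, and it meets $B_0$. The coset $g\langle\gamma\rangle$ therefore contains an element $g'$ with $|g'|\le D+\ell$. This shows that the stabilizer of $a^+$ is virtually cyclic, so it has infinite index. The same argument applies to $a^-$.

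By Lemma~\ref{dyn}(ii), the translates of any open neighborhood of $a^+$, or of $a^-$, now cover $\bar X$. We conclude by compactness.
\end{proof}

\subsection{Shadows}

For $j\ge2$ and $g\in\Gamma$, we define
\[
\Gamma_j=\{g\in\Gamma\mid g^{-1}o\notin U_{-j}\},\qquad S(g)=\partial X\cap gU_0,\qquad S'(g)=\partial X\cap gU_2.
\]
The sets $\Gamma_j$ decrease and have empty intersection. By Lemma~\ref{finite}, $\Gamma=\Gamma_jF_j$.

\begin{lemma}\label{shadows}
Let $g\in\Gamma_2$, $g'\in\Gamma$ and $R>0$.
\begin{enumerate}
\item $S'(g)\subset S(g)\subset O_{4D}(g)$.
\item If $O_R(g')$ meets $S(g)$, then $d(go,g'o)\le\big||g'|-|g|\big|+R+6D$.
\item If $O_R(g')$ meets $S'(g)$ and is not contained in $S(g)$, then $|g'|\le|g|+R+2D$.
\item There is a sequence $\varepsilon_j$ decreasing to $0$ such that, for $g\in\Gamma_j$, the set $S(g)$ lies in the ball of $\bar X$ of center $go$ and radius $\varepsilon_j$.
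\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\xi\in S(g)$, \eqref{through} gives $p\in gB_{-1}$ with $b_\xi(p)=-d(o,p)$, and $d(p,go)\le2D$.

(ii) If $g'o\in gU_{-1}$, a segment from $o$ to $g'o$ meets $gB_{-2}$, so $|g'|\ge|g|+d(go,g'o)-6D$. Otherwise, take $\xi$ in the intersection. By \eqref{through} there is $p\in gB_{-1}$ with
\[
R-|g'|\ge b_\xi(g'o)=d(g'o,p)+b_\xi(p)\ge d(go,g'o)-|g|-4D.
\]

(iii) If $g'o\notin gU_1$, choose $\xi\in O_R(g')\cap S'(g)$. If $g'o\in gU_1$, choose $\xi\in O_R(g')\setminus S(g)$. In both cases \eqref{through} gives $p\in gB_0\cup gB_1$ with
\[
R-|g'|\ge b_\xi(g'o)\ge b_\xi(p)\ge-|g|-2D.
\]

(iv) Take $g_n\in\Gamma_{j_n}$ with $j_n\to\infty$, and $z_n\in U_0$. Fix $x\in X$ and put $x_n=g_n^{-1}x$, $y_n=g_n^{-1}o$. We have $y_n\to a^-$. The distance $d(x_n,y_n)$ is constant, so for each $i$ the segments from $x_n$ to $y_n$ eventually avoid $B_i$. Therefore $x_n\to a^-$ as well. Now
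\[
b_{g_nz_n}(x)-b_{g_no}(x)=\pair{b_{x_n}}{b_{z_n}}-\pair{b_{y_n}}{b_{z_n}}.
\]
This tends to $0$ because $(y,z)\mapsto\pair{b_y}{b_z}$ is uniformly continuous on the compact set $(\bar X\setminus U_{-1})\times\overline{U_0}$. So the distance in $\bar X$ between $g_nz_n$ and $g_no$ tends to $0$.
\end{proof}

Let
\[
\Omega_j=\bigcup_{g\in\Gamma_j}S(g),\qquad \Omega=\bigcap_{j\ge2}\Omega_j.
\]
A point of $\Omega$ lies in $S(g)$ for infinitely many $g\in\Gamma_2$, so it is radial. Since $ga^+\in S(g)$, it also lies in the closure of $\Gamma a^+$.

\begin{lemma}\label{cover}
There is an integer $N$ with the following property. For each $j\ge2$, there is $G_j\subset\Gamma_j$ such that the sets $S(g)$, $g\in G_j$, cover $\Omega_j$, and each point lies in $S'(g)$ for at most $N$ elements $g\in G_j$.
\end{lemma}

\begin{proof}
List $\Gamma_j$ in nondecreasing order of $|g|$, and discard the elements whose set $S(g)$ is contained in that of an earlier element. The union is unchanged. Suppose that $g$ precedes $g'$, that both are kept and that $S'(g)$ meets $S'(g')$. Lemma~\ref{shadows} with $R=4D$ gives $|g'|\le|g|+6D$ and then $|g^{-1}g'|\le16D$. So we can take $N=\#\{f\in\Gamma\mid|f|\le16D\}$.
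\end{proof}

\section{Invariant measures on the space of horofunctions}\label{S3}

We now turn to Theorem~\ref{C}. We first show that an invariant measure on $\Hrad$ only sees the centers in $\Omega$. The covering lemma then produces extra invariance in the direction of $\reals$, and this reduces the problem to conformal measures on $\partial X$.

\subsection{Typical centers}

\begin{proposition}\label{typical}
Let $\mu$ be an invariant Radon measure on $\Hor$. Then $\mu$-almost every $h\in\Hrad$ has its center in $\Omega$.
\end{proposition}

\begin{proof}
Fix $j\ge2$ and $R>0$, and put
\[
A_g=\{h\in\Hor\mid |h(o)|\le R,\ [h]\in O_R(g)\setminus\Omega_j\}.
\]
By the Borel--Cantelli lemma, it suffices to prove that $\sum_g\mu(A_g)<\infty$.

Let $c=\max_{f\in F_j}|f|$. For each $g$, choose $\hat g\in\Gamma_j$ with $d(go,\hat go)\le c$. By Lemma~\ref{finite}, we can also choose $f\in F_j$ and a Borel set $A'_g\subset A_g$ such that $\mu(A'_g)\ge\mu(A_g)/\#F_j$ and $fg^{-1}[h]\in U_2$ for all $h\in A'_g$. The set
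\[
E_g=\hat gfg^{-1}A'_g
\]
has the same measure as $A'_g$, and its elements are centered in $S'(\hat g)$.

Let $h\in A'_g$ and $k=\hat gfg^{-1}h$. The number $k(\hat go)=h(gf^{-1}o)$ is within $2R+c$ of $-|g|$. By Lemma~\ref{shadows}(i), $k(\hat go)-k(o)$ is within $4D+c$ of $-|g|$. Hence all the sets $E_g$ lie in the compact set $\{|k(o)|\le2R+2c+4D\}$.

Suppose that $E_g$ meets $E_{g'}$, with $|g|\le|g'|$, and put $R'=R+4D+2c$. The set $O_{R'}(g')$ contains $S'(\hat g')$, so it meets $S'(\hat g)$. It is not contained in $S(\hat g)\subset\Omega_j$, because $A_{g'}$ is nonempty. By items (iii) and (ii) of Lemma~\ref{shadows}, $d(go,g'o)$ is bounded in terms of $R$, $c$ and $D$. Thus the sets $E_g$ overlap with bounded multiplicity inside a compact set, and $\sum_g\mu(E_g)$ is finite.
\end{proof}

\subsection{Invariance under the addition of constants}

The next lemma is a standard fact on skew products, see \cite{ANSS,Sar}. We include a proof.

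\begin{lemma}\label{skew}
Let $\mu$ be a nonzero ergodic invariant Radon measure on $\Hor$. There are a closed subgroup $L_\mu\subset\reals$ and a Borel set $Y$ of full measure such that
\begin{equation}\label{Y}
h\in Y\ \text{ and }\ h+s\in Y\quad\Longrightarrow\quad s\in L_\mu,
\end{equation}
and such that, if $L_\mu=\reals$, then $\dd\mu=e^{\alpha t}\,\dd\nu(\xi)\,\dd t$ for some $\alpha\in\reals$ and some finite measure $\nu$ on $\partial X$.
\end{lemma}

\begin{proof}
Choose a positive continuous $\mu$-integrable function $w$, and disintegrate $\mu$ over the projection of $w\mu$ to $\partial X$. We obtain nonzero Radon measures $\mu_\xi$ on $\reals$. For $h=b_\xi+t$, let $m_h$ be the class, up to positive factors, of the measure $E\mapsto\mu_\xi(E+t)$. By \eqref{action}, the elements of $\Gamma$ map fibers to fibers by translations. The uniqueness of the disintegration gives $m_{gh}=m_h$ almost everywhere. The space of classes is countably separated, by ratios of integrals of test functions. Hence $m_h$ is the class of a fixed measure $m$ for all $h$ in a Borel set $Y$ of full measure.

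Let $L_\mu$ be the closed group of those $s$ for which $m(\,\cdot+s)$ is proportional to $m$. Then \eqref{Y} holds. If $L_\mu=\reals$, the factor of proportionality is a continuous character $e^{\alpha s}$. So $m$, and with it almost every $\mu_\xi$, is a multiple of $e^{\alpha t}\dd t$.
\end{proof}

\begin{proposition}\label{extra}
If moreover $\mu$ is carried by $\Hrad$, then $L\subset L_\mu$.
\end{proposition}

\begin{proof}
By Proposition~\ref{typical}, there is a compact set $K\subset Y$ of positive measure whose elements are centered in $\Omega$. Let $\mathcal F=\{f\in\Gamma\mid fU_0\subset U_2\}$. For $f\in\mathcal F$, the function
\[
\sigma_f(y,\zeta)=\pair{b_y}{fb_\zeta}-\pair{b_y}{b_\zeta}
\]
is continuous on the compact set $(\bar X\setminus U_{-1})\times\overline{U_0}$. Fix a finite subset $F$ of $\mathcal F$, and a bound $C$ for the functions $|\sigma_f|$, $f\in F$.

\textbf{Maps that barely move the centers.} For each $j\ge2$, Lemma~\ref{cover} lets us partition $K$ into Borel sets $K_g$, $g\in G_j$, with the elements of $K_g$ centered in $S(g)$. For $f\in F$, define $T_{j,f}:K\to\Hor$ by $T_{j,f}h=gfg^{-1}h$ on $K_g$. The elements of $T_{j,f}K_g$ are centered in $S'(g)$. By the invariance of $\mu$, for every Borel set $E$,
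\begin{equation}\label{mult}
\mu(T_{j,f}^{-1}E)=\sum_{g\in G_j}\mu(E\cap gfg^{-1}K_g)\le N\mu(E).
\end{equation}
The map $T_{j,f}$ moves the centers by at most $2\varepsilon_j$. For $h\in K_g$, the formula $\pair{b_y}k=k(y)-d(o,y)$ with $y=g^{-1}o$ gives
\begin{equation}\label{shift}
(T_{j,f}h)(o)-h(o)=\sigma_f(g^{-1}o,g^{-1}[h]).
\end{equation}

\textbf{Passage to the limit.} Let $K'=K+[-C,C]$, and let $W_j$ be its closed $2\varepsilon_j$-neighborhood in $\partial X\times\reals$. Then $T_{j,f}K\subset W_j$, and $\mu(W_j\setminus(K'\cap Y))\to0$. By \eqref{mult}, for large $j$ there is $h_j\in K$ such that
\[
T_{j,f}h_j\in K'\cap Y\subset K+L_\mu\quad\text{for all }f\in F,
\]
where the inclusion comes from \eqref{Y}. Let $g_j\in G_j$ be such that $h_j\in K_{g_j}$. We have $g_j^{-1}o\to a^-$ and, along a subsequence, $h_j\to h\in K$ and $g_j^{-1}[h_j]\to\zeta\in\overline{U_0}$. By \eqref{shift}, $T_{j,f}h_j$ converges to $h+\sigma_f(a^-,\zeta)$. This limit is in the closed set $K+L_\mu$, so \eqref{Y} yields
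\begin{equation}\label{inL}
\sigma_f(a^-,\zeta)\in L_\mu
\end{equation}
for all $f\in F$. Each condition \eqref{inL} is closed in $\zeta$ and $F$ is arbitrary. By compactness, a single $\zeta\in\overline{U_0}$ satisfies \eqref{inL} for all $f\in\mathcal F$.

\textbf{Choice of the elements.} Let $g\in\Gamma$ with $ga^+\ne a^-$. By Lemma~\ref{dyn}(ii), $\gamma^ng\gamma^n$ and $\gamma^{2n}$ belong to $\mathcal F$ for large $n$. The difference of the two corresponding numbers \eqref{inL} is
\[
\pair{b^-}{\gamma^ng\gamma^nb_\zeta}-\pair{b^-}{\gamma^{2n}b_\zeta}
=\pair{b^-}{g(\gamma^nb_\zeta-n\ell)}-\pair{b^-}{b_\zeta}.
\]
By items (iii) and (iv) of Lemma~\ref{dyn}, it converges to $\pair{b^-}{gb^+}$, which therefore lies in $L_\mu$.
\end{proof}

\subsection{Conformal measures}

Let $\nu$ be a nonzero finite measure on $\partial X$. By \eqref{action}, $e^{\alpha t}\,\dd\nu\,\dd t$ is invariant if and only if
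\[
\nu(gE)=\int_Ee^{-\alpha b_\zeta(g^{-1}o)}\,\dd\nu(\zeta)
\]
for all $g\in\Gamma$ and all Borel sets $E$. We then say that $\nu$ is \textit{$\alpha$-conformal}. When $\delta$ is finite, Patterson's construction provides a $\delta$-conformal measure \cite{Pat,Cou}. The next result belongs to Patterson--Sullivan theory, compare \cite{Cou,Yang}. It follows quickly from Section~\ref{S2}.

\begin{proposition}\label{conformal}
Let $\nu$ be an $\alpha$-conformal measure.
\begin{enumerate}
\item If $\nu(\Omega)>0$, then $\alpha=\delta$ and $\Gamma$ is divergent.
\item If $\nu'$ is $\alpha$-conformal and gives full measure to $\Omega$, then $\nu'\ll\nu$.
\item If $\alpha=\delta$ and $\Gamma$ is divergent, the set of radial points has positive $\nu$-measure.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $C$ for positive constants. By Lemma~\ref{finite}, $\nu(\partial X\cap U_2)>0$. For $g\in\Gamma_2$ and $\zeta\in\partial X\cap U_0$, the number $b_\zeta(g^{-1}o)=-b_{g\zeta}(go)$ lies between $|g|-4D$ and $|g|$. Hence
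\begin{equation}\label{shadowlemma}
C^{-1}e^{-\alpha|g|}\le\nu(S'(g))\le\nu(S(g))\le Ce^{-\alpha|g|},\qquad g\in\Gamma_2.
\end{equation}
By Lemma~\ref{shadows}(ii), the sets $S(g)$ with $g\in\Gamma_2$ and $n\le|g|\le n+1$ overlap with multiplicity bounded independently of $n$. Since $\Gamma=\Gamma_2F_2$, we deduce that
\begin{equation}\label{annulus}
\sup_n\sum_{g\in\Gamma,\ n\le|g|\le n+1}e^{-\alpha|g|}<\infty.
\end{equation}

(i) By \eqref{annulus}, $\delta\le\alpha$. By \eqref{shadowlemma} and the Borel--Cantelli lemma, $\sum_ge^{-\alpha|g|}=\infty$.

(ii) Let $E\subset\Omega$ be compact and let $E_j$ be its closed $2\varepsilon_j$-neighborhood in $\partial X$. Summing over the elements $g\in G_j$ for which $S(g)$ meets $E$, we get
\[
\nu'(E)\le\sum\nu'(S(g))\le C\sum\nu(S'(g))\le CN\nu(E_j).
\]
Letting $j\to\infty$ and using inner regularity, we obtain $\nu'\le CN\nu$.

(iii) Put $P(T)=\sum_{|g|\le T}e^{-\delta|g|}$. It tends to infinity, and $P(T+1)/P(T)\to1$ by \eqref{annulus}. If $g,g'\in\Gamma_2$, $|g|\le|g'|$ and $S(g)$ meets $S(g')$, then $|g^{-1}g'|\le|g'|-|g|+10D$. So
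\[
\nu(S(g)\cap S(g'))\le\nu(S(g'))\le Ce^{-\delta|g|}e^{-\delta|g^{-1}g'|}.
\]
For large $T$, summing over the elements of $\Gamma_2$ with $|g|,|g'|\le T$, we find
\[
\sum_g\nu(S(g))\ge C^{-1}P(T),\qquad \sum_{g,g'}\nu(S(g)\cap S(g'))\le CP(T)^2.
\]
By the Kochen--Stone form of the second Borel--Cantelli lemma \cite{KS}, the points lying in infinitely many of these sets $S(g)$ form a set of positive measure. They are radial.
\end{proof}

\subsection{The group $L$ and the classification}

Let $\Lambda$ be the closure of $\Gamma a^+$. Item (ii) below adapts the classical cross-ratio argument for the non-arithmeticity of the length spectrum.

\begin{lemma}\label{L}
\begin{enumerate}
\item $L$ contains the translation length of every simple contracting axis.
\item If $\Lambda$ is connected, then $L=\reals$.
\item If $s\notin L$, an ergodic invariant Radon measure carried by $\Hrad$ is singular with respect to its image by $h\mapsto h+s$.
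\end{enumerate}
\end{lemma}

\begin{proof}
The numbers $\pair{fb^-}{gb^+}$, with $f,g\in\Gamma$, belong to $L$ whenever they are finite.

(i) Let $\gamma_1$ have a simple contracting axis $a_1$ with translation length $\ell_1$. Choose $f$ and $g$ with $fa^-\ne a_1^+$ and $ga^+\ne a_1^-$. By Lemma~\ref{dyn} applied to $a_1$, the sequence $\pair{fb^-}{\gamma_1^ngb^+}-n\ell_1$ has a finite limit. Taking differences of consecutive terms gives $\ell_1\in L$.

(ii) For $f,f'\in\Gamma$, the function
\[
\Psi(\xi)=\pair{fb^-}{b_\xi}-\pair{f'b^-}{b_\xi}
\]
is continuous on $\Lambda\setminus\{fa^-,f'a^-\}$. It takes values in $L$ at the points of $\Gamma a^+$, hence on all of this set. Lemmas~\ref{dyn}(ii) and~\ref{finite} show that $a^-\in\Lambda$ and that we can choose $fa^-\ne f'a^-$. By upper semicontinuity of the pairing, $\Psi$ then extends to a continuous map $\Lambda\to[-\infty,+\infty]$ with $\Psi(fa^-)=-\infty$ and $\Psi(f'a^-)=+\infty$. If $\Lambda$ is connected, $\Psi$ takes every real value.

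(iii) For $h$ centered in $\Lambda$, let $\phi(h)\in\reals/L$ be the class of $\pair{fb^-}h$, where $fa^-\ne[h]$. By the proof of (ii), it does not depend on $f$. So $\phi$ is continuous and $\Gamma$-invariant, and $\phi(h+s)=\phi(h)+s$. It is defined almost everywhere by Proposition~\ref{typical}, and it is almost everywhere constant by ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
An invariant Radon measure carried by $\Hrad$ is an integral of ergodic invariant measures \cite{GS}. Almost all of them are carried by $\Hrad$ and integrate a fixed positive continuous function, so they are Radon. It is therefore enough to count the ergodic ones. If $L\ne\reals$, Lemma~\ref{L}(iii) shows that there cannot be exactly one up to a factor.

Assume $L=\reals$, and let $\mu$ be a nonzero ergodic measure carried by $\Hrad$. By Proposition~\ref{extra} and Lemma~\ref{skew}, $\dd\mu=e^{\alpha t}\,\dd\nu\,\dd t$. The measure $\nu$ is $\alpha$-conformal, and it gives full measure to $\Omega$ by Proposition~\ref{typical}. By Proposition~\ref{conformal}(i), $\alpha=\delta$ and $\Gamma$ is divergent. If $\mu'$ is a second such measure, Proposition~\ref{conformal}(ii) gives $\mu'\ll\mu$. The density is invariant, hence constant.

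Conversely, if $\Gamma$ is divergent and $\nu$ is a Patterson measure, the restriction of $e^{\delta t}\,\dd\nu\,\dd t$ to $\Hrad$ is invariant, and it is nonzero by Proposition~\ref{conformal}(iii). The last assertion of the theorem is contained in Lemma~\ref{L}.
\end{proof}

\section{Divergence of geodesic rays}\label{S4}

In the rest of the article, $M=X/\Gamma$ is a compact manifold without conjugate points and $X$ is its universal cover. The exponential maps of $X$ are diffeomorphisms. So all geodesics minimize, the segment $[x,y]$ depends continuously on its endpoints, and $d$ is smooth off the diagonal. Geodesics have unit speed.

\subsection{Regularity of horofunctions}

We say that $h\in\Hor$ \textit{calibrates} a geodesic if it decreases at unit rate along it. The following fact is classical for Busemann functions.

\begin{lemma}\label{regular}
Every $h\in\Hor$ is of class $C^{1,1}$. Through each $x\in X$ passes a unique complete geodesic calibrated by $h$, and its velocity at $x$ is $-\nabla h(x)$. The map $(x,h)\mapsto\nabla h(x)$ is continuous.
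\end{lemma}

\begin{proof}
Let $x_n\to[h]$, and let $c$ be a limit of the complete geodesics starting at $x$ towards $x_n$. Then $h(c(t))=h(x)-t$ for all $t\in\reals$. Hence
\[
h(x)+1-d(\,\cdot\,,c(-1))\le h\le h(x)-1+d(\,\cdot\,,c(1)),
\]
with equality at $x$. On the ball of center $x$ and radius $1/2$, both bounds are smooth and have Hessians bounded independently of $x$. So $h$ is semiconvex and semiconcave, hence $C^{1,1}$, and $\nabla h(x)=-c'(0)$. Any calibrated segment is tangent to $-\nabla h$, which gives uniqueness. Continuity follows, since calibration passes to the limit.
\end{proof}

\subsection{Divergence in dimension at most $3$}

We need three standard properties of a Gromov hyperbolic space \cite{CDP}. First, segments whose endpoints are at bounded distance stay at bounded distance. Second, all geodesics are contracting with the same constant $D$. Applying Definition~\ref{def} twice, we see that if $\gamma$ has an axis $a$ with translation length $\ell\ge D$, then
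\begin{equation}\label{H1}
d(x,\gamma x)\ge\ell+2d(x,a)-4D.
\end{equation}
Third, there is a constant $\kappa$ such that the translation length of any axial isometry satisfies
\begin{equation}\label{H2}
\ell\ge d(x,\gamma x)-2(\gamma^{-1}x\,|\,\gamma x)_x-\kappa,
\end{equation}
where $(\cdot\,|\,\cdot)_x$ is the Gromov product.

The idea of the proof is to join two parallel recurrent geodesics by a continuum of critical points of a difference of horofunctions. The Morse theory of displacement functions used below comes from C.~Croke and V.~Schroeder \cite{CS}. The final use of Sard's theorem is modeled on the study of the Mather quotient in \cite{FFR}.

\begin{proof}[Proof of Theorem~\ref{D}]
Suppose that \eqref{div} fails at $x$. After extraction, the segments $[x,y_n]$ and $[x,z_n]$ converge to distinct rays $r_1$ and $r_2$. The sequences $y_n$ and $z_n$ also define horofunctions $h_1$ and $h_2$ vanishing at $x$, such that $h_i$ calibrates $r_i$ and $h_1-h_2$ is bounded. By hyperbolicity, $d(r_1(t),r_2(t))$ is bounded by a constant $C_0$ for $t\ge0$. The functions $h_2(r_1(t))+t$ and $h_1(r_2(t))+t$ are nondecreasing and bounded. They are positive for $t>0$ by Lemma~\ref{regular}. Let $\lambda_1,\lambda_2>0$ be their limits.

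\textbf{A recurrent configuration.} Let $\mathcal C$ be the set of quadruples $(k_1,k_2,c_1,c_2)$, made of two horofunctions and two complete geodesics, such that for all $t\in\reals$ we have $d(c_1(t),c_2(t))\le C_0$ and
\[
k_1(c_1(t))=k_2(c_2(t))=-t,\qquad k_2(c_1(t))=\lambda_1-t,\qquad k_1(c_2(t))=\lambda_2-t.
\]
It is nonempty, because it contains a limit of $\Gamma$-translates of $(h_1+n,h_2+n,r_1(n+\cdot),r_2(n+\cdot))$. The quotient $\mathcal C/\Gamma$ is compact, and the formula $(k_1+t,k_2+t,c_1(t+\cdot),c_2(t+\cdot))$ defines a continuous flow on it. We fix a quadruple whose class is recurrent. There are then $t_n\to+\infty$ and $\gamma_n\in\Gamma$ such that
\begin{equation}\label{rec}
k_i\circ\gamma_n+t_n\to k_i,\qquad d(\gamma_nc_i(0),c_i(t_n))\to0,\qquad i=1,2.
\end{equation}
Put
\[
\Delta_n(y)=d(y,\gamma_ny),\qquad \rho_n=\max_i\Delta_n(c_i(0))+\tfrac1n,\qquad V_n=\{\Delta_n<\rho_n\}.
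\]
By \eqref{rec}, $\rho_n-t_n\to0$. For large $n$ we have $\gamma_n\ne1$, so $\Delta_n$ is smooth.

\textbf{Limits of points of $V_n$.} Suppose that $x_n\in V_n$ converges to $y\in X$, possibly along a subsequence. By \eqref{rec}, $k_i$ drops by $t_n+o(1)$ along $[x_n,\gamma_nx_n]$, and this segment has length less than $\rho_n$. Since $k_i$ is $1$-Lipschitz, any limit of these segments is a ray from $y$ calibrated by both $k_1$ and $k_2$. The same argument applies to $[\gamma_n^{-1}x_n,x_n]$, with the functions $k_i\circ\gamma_n+t_n$. By Lemma~\ref{regular}, $y$ is a critical point of
\[
u=k_1-k_2,
\]
and the two segments converge to the two halves of the geodesic through $y$ calibrated by $k_1$. In particular, for $x_n=c_i(0)$ they converge to the two halves of $c_i$.

\textbf{The sets $V_n$ are thin and connected.} Since $M$ is compact, $\gamma_n$ has an axis $a_n$, with translation length $\ell_n$. For $y=c_1(0)$, the products $(\gamma_n^{-1}y\,|\,\gamma_ny)_y$ are bounded; otherwise the two halves of $c_1$ would stay at bounded distance. By \eqref{H2}, $\rho_n-\ell_n$ is bounded above. By \eqref{H1}, for large $n$, the function $\Delta_n$ is proper on $X/\langle\gamma_n\rangle$, and $V_n$ lies within a distance $C_1$ of $a_n$, with $C_1$ independent of $n$.

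Let $y$ be a critical point of $\Delta_n$. By the first variation formula, $\gamma_n$ translates the geodesic through $y$ and $\gamma_ny$. This geodesic minimizes, so for all $z\in X$ and $m\ge1$,
\[
m\Delta_n(y)=d(y,\gamma_n^my)\le m\Delta_n(z)+2d(y,z).
\]
Thus all the critical points of $\Delta_n$ are global minima. By properness, the flow of $-\nabla\Delta_n$ carries any compact subset of $X$ into $V_n$. It also maps $V_n$ into itself in positive time. Consequently, there is a path $p_n:[0,1]\to V_n$ from $c_1(0)$ to $c_2(0)$.

\textbf{A continuum of critical points.} For $s\in[0,1]$, $m\in\mathbb Z$ and $\theta\in[0,1]$, let $P_n(s,m+\theta)$ be the image by $\gamma_n^m$ of the point at proportion $\theta$ along $[p_n(s),\gamma_np_n(s)]$. If $z\in[y,\gamma_ny]$, then
\[
\Delta_n(z)\le d(z,\gamma_ny)+d(\gamma_ny,\gamma_nz)=\Delta_n(y).
\]
So $P_n$ is a continuous map from $[0,1]\times\reals$ to $V_n$.

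Parametrize $a_n$ so that $d(a_n(0),c_1(0))\le C_1$, and let $\beta_n$ be its forward Busemann function, with $\beta_n(a_n(t))=-t$. The function $\beta_n\circ P_n$ drops by $\ell_n$ when the second variable increases by $1$. For large $m$, it is positive on the bottom side of the rectangle $[0,1]\times[-m,m]$ and negative on the top side. Its zero set therefore contains a compact connected set joining the two other sides. Let $Z_n$ be the image of this set by $P_n$. It lies in $V_n\cap\{\beta_n=0\}$, hence in the closed ball of center $c_1(0)$ and radius $3C_1$.

For $i=1,2$, the set $Z_n$ meets the broken geodesic $\bigcup_m\gamma_n^m[c_i(0),\gamma_nc_i(0)]$. On the segments with $m\notin\{-1,0\}$ we have $|\beta_n|\ge2\ell_n-\rho_n-|\beta_n(c_i(0))|$, which is positive for large $n$. So $Z_n$ meets one of the two segments adjacent to $c_i(0)$. Let $Z$ be a Hausdorff limit of a subsequence of $Z_n$. It is connected and, by the second step, it meets both $c_1$ and $c_2$ and consists of critical points of $u$. Since $u=-\lambda_1$ on $c_1$ and $u=\lambda_2$ on $c_2$, every number in $[-\lambda_1,\lambda_2]$ is a critical value of $u$.

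\textbf{The contradiction.} Through a critical point of $u$ passes a complete geodesic calibrated by $k_1$ and $k_2$. It consists of critical points, $u$ is constant on it, and it meets a sphere of center $o$ and positive integer radius. So every critical value of $u$ is a critical value of the restriction of $u$ to one of countably many smooth manifolds of dimension at most $2$. By S.~M.~Bates's version of Sard's theorem \cite{Bates}, the critical values of a $C^{1,1}$ function on such a manifold form a Lebesgue null set. They cannot fill $[-\lambda_1,\lambda_2]$.
\end{proof}

\section{Unique ergodicity on compact manifolds}\label{S5}

It remains to check the hypotheses of Theorem~\ref{C} on compact manifolds, to construct several measures in higher rank, and to translate the results to the unit tangent bundle.

\subsection{Manifolds with a contracting closed geodesic}

\begin{theorem}\label{compact}
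Let $M=X/\Gamma$ be a compact manifold without conjugate points. Assume that \eqref{div} holds and that some element of $\Gamma$ has a contracting axis. Then the invariant Radon measures on $\Hor$ are the multiples of $e^{\delta t}\,\dd\nu\,\dd t$, where $\nu$ is a Patterson measure.
\end{theorem}

\begin{proof}
The complements of the balls of $X$ are connected. So $\Gamma$ has one end and is not virtually cyclic. Moreover, $\partial X$ is connected, being the decreasing intersection of the closures of these complements.

If $y_n\to\xi\in\partial X$ and $d(y_n,z_n)$ is bounded, then $z_n\to\xi$. Indeed, the gradient of $b_{y_n}-b_{z_n}$ is bounded and tends pointwise to $0$ by \eqref{div}, and we can integrate it along $[o,x]$.

Equation \eqref{through} was proved without assuming the axis to be simple. Applying it at $x$ and at $o$, we see that if $x,o\notin gU_j$ and $\zeta\in g\overline{U_{j+1}}$, then
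\begin{equation}\label{sandwich}
b_p(x)\le b_\zeta(x)\le b_q(x)\quad\text{for some }p,q\in gB_j.
\end{equation}
Let $\zeta$ be an accumulation point of a sequence having feet tending to $+\infty$. For each $x$, \eqref{sandwich} holds with $g=1$ and all large $j$. The points $p$ and $q$ converge to $a^+$ as $j\to\infty$, so $\zeta=a^+$. Reversing the axis, we obtain the same conclusion for $a^-$. Thus the axis is simple.

Now let $\xi\in\partial X$. Since $M$ is compact and $\Gamma=\Gamma_2F_2$, there are $g_n\in\Gamma_2$ with $g_no\to\xi$. Given $x\in X$, the segment $[o,x]$ avoids $g_nB_{-2}$ for large $n$, so $x\notin g_nU_{-1}$. Then \eqref{sandwich}, with $g=g_n$, $j=-1$ and $\zeta=g_na^+$, shows that $g_na^+\to\xi$. Hence $\Gamma a^+$ is dense in the connected set $\partial X$, and $L=\reals$.

Finally, $\delta$ is finite because $M$ is compact, so $e^{\delta t}\,\dd\nu\,\dd t$ is a nonzero invariant Radon measure on $\Hor=\Hrad$. By Theorem~\ref{C}, $\Gamma$ is divergent and this measure is unique up to a factor.
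\end{proof}

\subsection{Manifolds of higher rank}

\begin{proposition}\label{higher}
If $M$ is compact, nonpositively curved and of rank at least $2$, then $\Hor$ has two nonproportional invariant Radon measures.
\end{proposition}

\begin{proof}
If $M$ is flat, $\Gamma$ acts on the sphere $\partial X$ through a finite group. The product of the counting measure of any orbit by $\dd t$ is invariant, and there are infinitely many orbits.

Assume that $M$ is not flat. Then $\delta$, which is the volume entropy of $X$, is positive \cite{Avez}. Say that a nonzero Radon measure $\mu$ on $\Hor$ has exponent $\alpha$ if $\mu(E+s)=e^{\alpha s}\mu(E)$ for all $E$ and $s$. Patterson's construction gives an invariant measure of exponent $\delta$. It suffices to find one of exponent $\alpha<\delta$ that is invariant by a subgroup of finite index, since we can then add up its finitely many translates. By rank rigidity \cite{Bal,BS}, $X$ is either a Riemannian product or a symmetric space of noncompact type and rank at least $2$.

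In the first case, the de Rham factors have cocompact isometry groups, so their volume entropies exist as limits \cite{Man}. Comparing balls with products of balls, we see that the squares of these entropies add up to $\delta^2$. Write $X=X_1\times X_2$, where $X_2$ is an irreducible factor of positive entropy. The entropy $\delta_1$ of $X_1$ is less than $\delta$, and a finite index subgroup of $\Gamma$ preserves both factors. Patterson's construction, applied to the volume of $X_1$ in place of an orbit, gives a measure of exponent $\delta_1$ on the horofunctions of $X_1$, invariant by all the isometries of $X_1$. Composition with the projection $X\to X_1$ embeds these horofunctions as a closed subset of $\Hor$. This yields the required measure.

In the second case, let $G$ be the identity component of the isometry group, which has finite index. Let $H$ be a unit vector on an extremal ray of the positive Weyl chamber, and let $\xi\in\partial X$ be its endpoint. The stabilizer of $\xi$ is a maximal parabolic subgroup, with Langlands decomposition $M_\xi\exp(\reals H)N_\xi$. The stabilizer of $b_\xi$ is the unimodular group $M_\xi N_\xi$. So the closed orbit $Gb_\xi\cong G\xi\times\reals$ has a $G$-invariant Radon measure. Its exponent is the trace of $\operatorname{ad}H$ on the Lie algebra of $N_\xi$, namely $2\rho(H)$, where $2\rho$ is the sum of the positive roots with multiplicities. Since $\rho$ is regular and $H$ is singular, $2\rho(H)<2\|\rho\|=\delta$.
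\end{proof}

\subsection{Back to the unit tangent bundle}

\begin{lemma}\label{foliation}
Assume that $X$ is nonpositively curved, or that it is Gromov hyperbolic and satisfies \eqref{div}. Then the unstable horospheres form a continuous foliation of $T^1M$. Its invariant transverse Radon measures correspond linearly and bijectively to the $\Gamma$-invariant Radon measures on $\Hor$.
\end{lemma}

\begin{proof}
In both cases \eqref{div} holds, by comparison with the Euclidean plane in the first one. Also, two rays calibrated by one horofunction stay at bounded distance, since they are limits of segments with a common endpoint.

The map $(x,\xi)\mapsto\nabla b_\xi(x)$ from $X\times\partial X$ to $T^1X$ is continuous and proper. It is onto, because $v$ is a gradient vector of the Busemann function of $-v$. Suppose that $\nabla b_\xi(x)=\nabla b_{\xi'}(x)$. Then the rays from any point $y$ calibrated by $b_\xi$ and $b_{\xi'}$ stay at bounded distance, so they coincide by \eqref{div}. Hence $\xi=\xi'$, and the map is a homeomorphism.

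For $v=\nabla b_\xi(x)$, put $h_v=b_\xi-b_\xi(x)$. The map $v\mapsto h_v$ from $T^1X$ onto $\Hor$ is $\Gamma$-equivariant, and its fibers are the unstable horospheres. They are connected, because $X$ retracts onto $\{h=0\}$ along the geodesics calibrated by $h$. Near a given point, choose coordinates $(x_1,\dots,x_m)$ on $X$ with $\partial b_\xi/\partial x_m\ne0$. Then $v\mapsto(x_1,\dots,x_{m-1},h_v)$ is a local homeomorphism to $\reals^{m-1}\times\Hor$. These maps are foliation charts. They identify small transversals with open subsets of $\Hor$, and the holonomy maps become the identity. As the fibers are connected, an invariant transverse measure on $T^1X$ is the same as a measure on $\Hor$. Those that descend to $T^1M$ are the $\Gamma$-invariant ones.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
In case (i), \eqref{div} holds by hypothesis or by Theorem~\ref{D}, and every nontrivial element of $\Gamma$ has a contracting axis. We apply Theorem~\ref{compact} and Lemma~\ref{foliation}.

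In case (ii), if $M$ has rank $1$, some element of $\Gamma$ has an axis that bounds no flat half-plane \cite[Section III.3]{Bal}. Such an axis is contracting \cite[Theorem 5.4]{BF}, and we conclude in the same way. If the rank is at least $2$, we apply Proposition~\ref{higher} and Lemma~\ref{foliation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The group $\pi_1(M)$ is hyperbolic, so the horocyclic foliation is uniquely ergodic by Theorem~\ref{B}(i). In a flow box of a horocyclic flow, an invariant Radon measure is the product of the Lebesgue measure in time by a measure on the section. This gives a linear bijection between the Radon measures invariant by the flow and the invariant transverse measures; see \cite{BeSt} and \cite[Section 3]{BC1}. Since $T^1M$ is compact, the flow has exactly one invariant probability measure.
\end{proof}

\end{document}
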